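\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{cite}
\usepackage{hyperref}

\newcommand{\NP}{\textsf{NP}}
\newcommand{\sharpP}{\textsf{\#P}}

\title{Three-Page Book Embeddings with Fixed Order:\\ 3-Coloring Circle Graphs in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Three-Page Book Embeddings with Fixed Order}
\authorrunning{}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
It is a long-standing question whether one can decide in polynomial time if a graph admits a $3$-page book embedding with a prescribed vertex order or, equivalently, if a circle graph is $3$-colorable. The problem is easy for two pages and \NP-complete for four. An algorithm for three pages announced in 1992 was later refuted, and the best known running time is $n^{O(\log n)}$. We give a deterministic polynomial-time algorithm. In particular, deciding whether a DAG with a directed Hamiltonian path has upward book thickness at most $k$ takes polynomial time for $k\le 3$, while it is \NP-complete for $k\ge 4$. The algorithm handles lists of allowed pages, and it extends to counting embeddings and to finding one of minimum cost. More generally, weighted homomorphisms from circle graphs to a fixed simple graph $H$ can be counted in polynomial time if $H$ has no $4$-cycle, and the problem is \sharpP-hard otherwise.
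\end{abstract}

\section{Introduction}

A \emph{$k$-page book embedding} of a graph $G=(V,E)$ consists of a linear order $\pi$ of $V$ and a map $\sigma\colon E\to\{1,\dots,k\}$ that sends crossing edges to different \emph{pages}. Here two edges \emph{cross} if their four endpoints are distinct and alternate along $\pi$. The least $k$ for which such a pair $\langle\pi,\sigma\rangle$ exists is the \emph{book thickness} of $G$. The notion has been studied since the 1970s, with motivations from sorting by stacks and from circuit layout~\cite{EI71,BK79,CLR87}. Planar graphs have book thickness at most four~\cite{Yan89}, and recognizing graphs of book thickness two is already \NP-complete~\cite{BK79,CLR87}.

For a directed acyclic graph (DAG) one asks in addition that $\pi$ be a topological order. This gives \emph{upward book embeddings} (UBEs) and the \emph{upward book thickness} (UBT)~\cite{HPT99}. Bhore, Da Lozzo, Montecchiani, and N\"ollenburg~\cite{BDMN23} bounded the UBT of several families of outerplanar DAGs, and a constant bound for all outerplanar DAGs was obtained by Jungeblut, Merker, and Ueckerdt~\cite{JMU25}. The complexity of computing UBEs is almost completely understood. If both $\pi$ and $\sigma$ are to be found, the problem takes linear time for one page~\cite{HP99} and is \NP-complete for every $k\ge 2$~\cite{BDD+23,BDF+23}, although it is fixed-parameter tractable in the vertex cover number~\cite{BDMN23}. If $\sigma$ is prescribed, it is again \NP-complete for every $k\ge2$~\cite{ADHL17,DFR26}. The only entry marked as open in the 2026 overview of Da Lozzo, Frati, and Rutter~\cite[Table~1]{DFR26} is that of three pages with $\pi$ prescribed.

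With $\pi$ prescribed, the directions of the edges play no role, and the task is to $k$-color a \emph{circle graph}, that is, the intersection graph of a set of chords of a circle. For $k\le2$ this is a bipartiteness test. It is \NP-complete when $k$ is part of the input~\cite{GJMP80} and for each fixed $k\ge4$~\cite{Ung88}. For $k=3$, Unger~\cite{Ung92} announced an efficient algorithm in 1992. Dujmovi\'c and Wood~\cite{DW04} nevertheless posed the question for three pages, Eppstein~\cite{Epp14} pointed out gaps in the announcement, and Bachmann, Rutter, and Stumpf~\cite{BRS24} found a counterexample to the characterization on which it rests. Fixed-parameter algorithms are known~\cite{BGMN20}. For general inputs, the best previous result we know of is the $n^{O(\log n)}$-time algorithm of Ajaykrishnan, Ganian, Lokshtanov, and Surianarayanan~\cite{AGLS26}.

\paragraph{Contributions.}
We prove that circle graphs can be $3$-colored in polynomial time, even if every vertex has a list of allowed colors (Theorem~\ref{thm:main}). Hence $3$-page book embeddings with a fixed order can be computed in polynomial time, which fills the last entry of the classification above (Corollaries~\ref{cor:book} and~\ref{cor:ubt}). We then show that $3$-colorings of circle graphs can also be counted and optimized in polynomial time. The same holds for weighted homomorphisms to any fixed graph without a $4$-cycle (Theorem~\ref{thm:count}), and a $4$-cycle makes the weighted problem hard (Theorem~\ref{thm:dichotomy}). Absence of $4$-cycles was previously identified as the condition for subexponential algorithms on $P_t$-free graphs and on string graphs~\cite{GOR+19,OR20}.

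The algorithms rest on a combinatorial result (Section~\ref{se:structure}). We take two ideas from~\cite{AGLS26}. The first is that, of two families of chords that cross each other completely, one is monochromatic. The second is to use this fact in a binary search for a place at which to cut the diagram. In~\cite{AGLS26} each cut costs polynomially many guesses, and the guesses pile up over $O(\log n)$ levels of recursion. Our contribution is an invariant under which they do not pile up. We fix a single hierarchy of dyadic intervals. We show that the cuts can be chosen so that the colors of \emph{all} chords leaving a subproblem are described by $O(\log n)$ bits, in a format that depends only on the two ends of the subproblem. Dynamic programming over intervals then applies (Section~\ref{se:complexity}).

\section{Preliminaries}\label{se:prelims}

All graphs are finite and simple, and logarithms are binary.

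\paragraph{Chord diagrams.}
A \emph{chord diagram} $D$ with $m\ge1$ chords is a partition of $\{1,\dots,2m\}$ into pairs, called \emph{chords}. Two chords \emph{cross} if their endpoints alternate. The circle graph of $D$ has the chords as vertices and the crossing pairs as edges. A diagram for a given circle graph can be computed in quadratic time~\cite{Spi94}.

Let $N=2^h$ be the least power of two with $N\ge 2m+2$, so that $N=O(m)$. The \emph{points} are $0,1,\dots,N-1$. Every point is an endpoint of at most one chord, and no chord ends at $0$ or at $N-1$. For sets $X$ and $Y$ of points, we write $X<Y$ if $x<y$ for all $x\in X$ and $y\in Y$. If $X$ and $Y$ are disjoint, $D(X,Y)$ is the set of chords with one endpoint in each of them. For an interval $X$ of points, $L(X)$ and $R(X)$ are the sets of all points to the left and to the right of $X$, respectively.

\paragraph{Colorings.}
Let $H$ be a graph, whose vertices we call \emph{colors}. An \emph{$H$-coloring} of a set of chords assigns a color to each of them so that crossing chords receive adjacent colors. The graph $H$ is \emph{square-free} if it has no $4$-cycle as a subgraph. The triangle $K_3$ is square-free, and $K_3$-colorings are the usual $3$-colorings. A set of colored chords is \emph{monochromatic} if at most one color occurs in it, and \emph{mixed} otherwise. In particular, the empty set is monochromatic.

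\paragraph{Windows and blocks.}
A \emph{window} is a pair $(p,q)$ of points with $p<q$. Its \emph{interior} consists of the points strictly between $p$ and $q$. A chord \emph{meets} the window if it has an endpoint in the interior. It is \emph{enclosed} by the window if both endpoints are in the interior, and it \emph{leaves} the window if exactly one is. We write $\partial(p,q)$ for the set of leaving chords. An \emph{$H$-coloring of a window} is an $H$-coloring of the chords that meet it.

The \emph{dyadic intervals} are the set of all points and the intervals obtained from it by repeated halving. Two dyadic intervals are nested or disjoint. The \emph{blocks} of $(p,q)$ are $\{p\}$, $\{q\}$, and the maximal dyadic intervals that contain neither $p$ nor $q$. They partition the points. They arise by halving each of the at most $2h-1$ dyadic intervals that have more than one point and contain $p$ or $q$. Hence a window has at most $2h$ blocks. A block is \emph{inner} if it lies in the interior, and \emph{outer} otherwise. Thus $\{p\}$ and $\{q\}$ are outer, and the inner blocks are the maximal dyadic intervals contained in the interior.

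\paragraph{Splitting a window.}
An interior point $r$ \emph{splits} $(p,q)$ into the windows $(p,r)$ and $(r,q)$. The \emph{junction} of this split is the set $J$ consisting of $\partial(p,r)$, $\partial(r,q)$, and the chord that ends at $r$, if there is one. The chords meeting $(p,q)$ fall into three disjoint sets: those enclosed by $(p,r)$, those enclosed by $(r,q)$, and $J$. Note that $\partial(p,q)\subseteq J$.

\begin{lemma}\label{lem:glue}
Let $r$ split $(p,q)$ with junction $J$. An assignment of colors to the chords meeting $(p,q)$ is an $H$-coloring if and only if it restricts to $H$-colorings of $(p,r)$, of $(r,q)$, and of $J$.
\end{lemma}
\begin{proof}
Necessity is clear. For sufficiency, consider two crossing chords that meet $(p,q)$. If one is enclosed by $(p,r)$, then the other has an endpoint between its endpoints, so both meet $(p,r)$. The same holds for $(r,q)$. In the remaining case both chords belong to $J$. \qed
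\end{proof}

\section{Structure of Colorings of Circle Graphs}\label{se:structure}

In this section $H$ is square-free. We first introduce the invariant and show that it admits few colorings of the leaving chords (Section~\ref{sse:uniform}). We then show that it can always be maintained (Section~\ref{sse:pivot}).

\subsection{Uniform windows}\label{sse:uniform}

\begin{definition}\label{def:uniform}
A \emph{bundle} of a window is a nonempty set $D(X,Y)$, where $X$ is an inner block and $Y$ is an outer block. The window is \emph{uniform} under a coloring if each of its bundles is monochromatic.
\end{definition}

The bundles partition $\partial(p,q)$, and they do not depend on the coloring. The window $(0,N-1)$ has no bundle, so it is always uniform.

\begin{lemma}\label{lem:few}
For every window $(p,q)$, at most $6^{2h}=N^{2\log 6}$ of the $3$-colorings of $\partial(p,q)$ make the window uniform.
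\end{lemma}
\begin{proof}
Regard the points as lying on a circle. Starting after $p$, list the blocks in cyclic order as $X_1,\dots,X_a,Y_1,\dots,Y_b$, where the $X_i$ are the inner blocks and the $Y_j$ are the outer blocks. Then $a+b\le 2h$. If $i<i'$ and $j<j'$, every chord of $D(X_i,Y_j)$ crosses every chord of $D(X_{i'},Y_{j'})$. Hence bundles with the same value of $j-i$ receive pairwise distinct colors, which leaves at most $3!=6$ possibilities for each value. There are fewer than $2h$ values. \qed
\end{proof}

The next observation is the only place in this section where we use that $H$ is square-free. For three colors it comes from~\cite{AGLS26}.

\begin{lemma}\label{lem:cross}
Let $X<Y<X'<Y'$ be sets of points. In every $H$-coloring of $D(X,X')\cup D(Y,Y')$, at least one of $D(X,X')$ and $D(Y,Y')$ is monochromatic.
\end{lemma}
\begin{proof}
Every chord of the first set crosses every chord of the second. Suppose that colors $a\ne a'$ occur in the first set and colors $b\ne b'$ occur in the second. Then each of $a,a'$ is adjacent in $H$ to each of $b,b'$. As $H$ has no loops, the four colors are distinct and span a $4$-cycle, a contradiction. \qed
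\end{proof}

\subsection{Splitting a uniform window}\label{sse:pivot}

Fix a window $(p,q)$ with nonempty interior and an $H$-coloring $\sigma$ of it. Every set of chords considered below consists of chords that meet $(p,q)$, and so is colored by $\sigma$.

Let $B_1<\dots<B_\ell$ be the inner blocks. For $i=1,\dots,\ell$, let $Q_i$ be the largest dyadic interval that contains $q$ and is disjoint from $B_i$. Then $B_i<Q_i$, and therefore
\[
Q_1\supseteq Q_2\supseteq\dots\supseteq Q_\ell .
\]
The role of $Q_i$ is as follows. If we split at a point $r\in B_i$, then $q$ is no longer an end of the window $(p,r)$, and all blocks inside $Q_i$ merge into one. Their bundles merge as well, and the result could be mixed. The first step of the next definition prevents this.

\begin{definition}\label{def:pivot}
The \emph{pivot} of $(p,q)$ under $\sigma$ is the point $r$ found as follows.
\begin{enumerate}
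\item Call an index $i$ \emph{safe} if $D(B_j,Q_i)$ is monochromatic for every $j<i$. The index $1$ is safe. Let $i$ be the largest safe index.
\item Set $T=B_i$. While $T$ has more than one point, let $T_1<T_2$ be its halves. If $D(T_1,R(T))$ is monochromatic, \emph{discard} $T_1$ and replace $T$ by $T_2$. Otherwise discard $T_2$ and replace $T$ by $T_1$. At the end, $T=\{r\}$.
\end{enumerate}
\end{definition}

From now on, $i$ is the index chosen in Step~1 and $r$ is the pivot. The \emph{left pieces} are $B_1,\dots,B_{i-1}$ and the discarded halves to the left of $r$. The \emph{right pieces} are the discarded halves to the right of $r$ and $B_{i+1},\dots,B_\ell$. Every dyadic interval that lies in the interior of $(p,q)$ and avoids $r$ is contained in a piece. Hence the left pieces are the inner blocks of $(p,r)$, and the right pieces are the inner blocks of $(r,q)$.

\begin{lemma}\label{lem:pieces}
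The following sets are monochromatic:
\begin{enumerate}
\item[(a)] $D(L(B_i),Y)$, for every right piece $Y$;
\item[(b)] $D(X,Q_i)$, for every left piece $X$;
\item[(c)] $D(X,Y)$, for every left piece $X$ and every right piece $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider an iteration of Step~2 with current interval $T$. We have $L(T)<T_1<T_2<R(T)$. By the rule and by Lemma~\ref{lem:cross},
\begin{align}
T_1\text{ is discarded}\ &\Longrightarrow\ D(T_1,R(T))\text{ is monochromatic},\label{eq:left}\\
T_2\text{ is discarded}\ &\Longrightarrow\ D(L(T),T_2)\text{ is monochromatic}.\label{eq:right}
\end{align}

(a) If $Y$ is a discarded half of some $T\subseteq B_i$, then $L(B_i)\subseteq L(T)$, and \eqref{eq:right} applies. Otherwise $Y=B_k$ with $k>i$. Since $k$ is not safe, $D(B_j,Q_k)$ is mixed for some $j<k$. We cannot have $j<i$, because $Q_k\subseteq Q_i$ and $i$ is safe. Hence $i\le j<k$, and so
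\[
L(B_i)<B_j<B_k<Q_k .
\]
By Lemma~\ref{lem:cross}, $D(L(B_i),B_k)$ is monochromatic.

(b) If $X=B_j$ with $j<i$, the claim holds because $i$ is safe. If $X$ is a discarded half of some $T\subseteq B_i$, then $Q_i\subseteq R(T)$, and \eqref{eq:left} applies.

(c) If $X=B_j$ with $j<i$, then $X\subseteq L(B_i)$, and (a) applies. So let $X$ be the discarded left half of some $T$. If $Y\subseteq R(T)$, then \eqref{eq:left} applies. Otherwise $Y$ is the right half of an interval $T'$ and was discarded in a later iteration. Then $X\subseteq L(T')$, and \eqref{eq:right} applies to $T'$. \qed
\end{proof}

\begin{lemma}\label{lem:pivot}
If $(p,q)$ is uniform under $\sigma$ and $r$ is its pivot, then $(p,r)$ and $(r,q)$ are uniform under $\sigma$.
\end{lemma}
\begin{proof}
We use two facts. First, a bundle whose outer block is a single point has only one chord. Second, every piece lies in an inner block of $(p,q)$. Hence, by uniformity, the chords between a piece and any subset of an outer block of $(p,q)$ form a monochromatic set.

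Let $X$ be an inner block of $(p,r)$, that is, a left piece. Let $Y$ be an outer block of $(p,r)$ other than $\{p\}$ and $\{r\}$. Suppose that $q\in Y$. Then $Y\not\subseteq B_i$ because $q\notin B_i$, and $B_i\not\subseteq Y$ because $r\notin Y$. So $Y$ is disjoint from $B_i$, which gives $Y\subseteq Q_i$, and Lemma~\ref{lem:pieces}(b) applies. If $q\notin Y$, then $Y$ avoids $p$, $q$, and $r$. It therefore lies in an outer block of $(p,q)$, where the second fact applies, or in a right piece, where Lemma~\ref{lem:pieces}(c) applies.

Now let $Y$ be an inner block of $(r,q)$, that is, a right piece. Let $X$ be an outer block of $(r,q)$ other than $\{r\}$ and $\{q\}$. If $p\in X$, then $X$ is disjoint from $B_i$ by the same argument. So $X\subseteq L(B_i)$, and Lemma~\ref{lem:pieces}(a) applies. If $p\notin X$, then $X$ lies in an outer block of $(p,q)$ or in a left piece, and we conclude as before. \qed
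\end{proof}

Starting from $(0,N-1)$ and applying Lemma~\ref{lem:pivot} repeatedly, we obtain the main result of this section.

\begin{theorem}\label{thm:structure}
Let $H$ be square-free and let $\sigma$ be an $H$-coloring of a chord diagram. Then $(0,N-1)$ can be split recursively into windows with empty interior so that every window that occurs is uniform under $\sigma$.
\end{theorem}

The splits need not be balanced, and the recursion can have linear depth. This is harmless, since the bound of Lemma~\ref{lem:few} does not depend on how a window was reached.

\section{Complexity Results}\label{se:complexity}

We now turn Section~\ref{se:structure} into algorithms. We start with the decision problem and its consequences for book embeddings. We then treat counting and optimization, and finally show that square-freeness is the exact limit for the weighted problem.

\subsection{Polynomial-Time Algorithm for Three Pages}\label{sse:decision}

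Suppose that every chord has a list of allowed colors, which is a subset of $\{1,2,3\}$. A $3$-coloring of a set of chords is \emph{valid} if it respects the lists.

For each window $(p,q)$ we compute a set $\mathcal S(p,q)$ of colorings of $\partial(p,q)$, in order of increasing $q-p$. If $q=p+1$, the set contains only the empty coloring. Otherwise we consider every choice of
\begin{itemize}
\item an interior point $r$,
\item colorings $\tau_1\in\mathcal S(p,r)$ and $\tau_2\in\mathcal S(r,q)$, and
\item a color for the chord that ends at $r$, if there is one.
\end{itemize}
We accept the choice if these three assignments agree on common chords, their union $\tau$ is a valid $3$-coloring of the junction, and $(p,q)$ is uniform under $\tau$. For each accepted choice we add the restriction of $\tau$ to $\partial(p,q)$ to the set $\mathcal S(p,q)$.

\begin{lemma}\label{lem:dp}
The set $\mathcal S(p,q)$ consists exactly of the restrictions to $\partial(p,q)$ of the valid $3$-colorings of $(p,q)$ under which $(p,q)$ is uniform.
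\end{lemma}
\begin{proof}
We use induction on $q-p$. If $q=p+1$, no chord meets the window and the claim holds.

Consider an accepted choice. By induction, $\tau_1$ and $\tau_2$ extend to valid $3$-colorings $\sigma_1$ of $(p,r)$ and $\sigma_2$ of $(r,q)$. A chord colored by two of $\sigma_1$, $\sigma_2$, and $\tau$ belongs to the junction, where they agree. By Lemma~\ref{lem:glue}, their union is a valid $3$-coloring of $(p,q)$. It extends $\tau$, so the window is uniform under it.

Conversely, let $\sigma$ be a valid $3$-coloring of $(p,q)$ under which $(p,q)$ is uniform, and let $r$ be the pivot. By Lemma~\ref{lem:pivot} and by induction, the restrictions of $\sigma$ to $\partial(p,r)$ and $\partial(r,q)$ belong to $\mathcal S(p,r)$ and $\mathcal S(r,q)$, respectively. Together with $r$ and the color of the chord at $r$, if any, they form an accepted choice. This choice adds the restriction of $\sigma$ to $\mathcal S(p,q)$. \qed
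\end{proof}

\begin{theorem}\label{thm:main}
Given an $n$-vertex circle graph with a list of allowed colors from $\{1,2,3\}$ for each vertex, one can compute a $3$-coloring that respects the lists, or report that none exists, in $O(n^{15})$ time.
\end{theorem}
\begin{proof}
Compute a chord diagram of the graph and the sets $\mathcal S(p,q)$. Every chord is enclosed by $(0,N-1)$, and this window is always uniform. By Lemma~\ref{lem:dp}, a valid $3$-coloring exists if and only if $\mathcal S(0,N-1)$ contains the empty coloring. To recover one, store with each element of each set one choice that produced it.

By Lemmas~\ref{lem:few} and~\ref{lem:dp}, each set has at most $N^{2\log 6}$ elements. Hence there are $O(N^{3+4\log 6})$ choices in total. Each takes $O(N)$ time. Indeed, a left-to-right scan with one stack per color detects crossing chords of equal color, a second scan tests uniformity, and the sets can be stored as tries. Since $N=O(n)$ and $4+4\log 6<15$, the bound follows. \qed
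\end{proof}

We have not tried to optimize the exponent. We next translate the theorem to book embeddings.

\begin{corollary}\label{cor:book}
Given an $n$-vertex graph $G$ and an order $\pi$ of its vertices, one can compute a $3$-page book embedding $\langle\pi,\sigma\rangle$ of $G$, or report that none exists, in $O(n^{15})$ time. This also holds if each edge has a list of allowed pages.
\end{corollary}
\begin{proof}
Each page is outerplanar, so we reject if $G$ has more than $6n$ edges. Replace each vertex $v$ by consecutive points, one for each incident edge. The edges to neighbors that precede $v$ come first, from the nearest neighbor to the farthest. The edges to neighbors that follow $v$ come next, from the farthest to the nearest. Edges that share a vertex become chords that do not cross, and all other pairs cross as chords exactly when they cross in $\pi$. Thus the page assignments are the $3$-colorings of a diagram with $O(n)$ chords, and Theorem~\ref{thm:main} applies. \qed
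\end{proof}

\begin{corollary}\label{cor:ubt}
For DAGs with a directed Hamiltonian path, deciding whether the UBT is at most $k$ takes polynomial time for $k\le3$ and is \NP-complete for every fixed $k\ge4$.
\end{corollary}
\begin{proof}
Such a DAG has a single topological order. The case $k=3$ is Corollary~\ref{cor:book}, and the cases $k\le2$ follow by restricting the lists. For $k\ge4$, take a chord diagram, direct its chords from left to right, and join consecutive endpoints by directed edges where these are missing. The added edges cross nothing. So the resulting DAG has a $k$-page UBE if and only if the diagram is $k$-colorable, and the latter is \NP-complete to decide~\cite{Ung88}. \qed
\end{proof}

\subsection{Counting and Optimization}\label{sse:count}

Fix a square-free graph $H$ and a commutative semiring. Suppose that we are given a weight $w_e(c)$ for every chord $e$ and color $c$, and a weight $w_{e,f}(c,c')$ for every crossing pair $e,f$ and all colors $c,c'$. Each crossing pair is listed once. The \emph{partition function} is
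\[
Z=\sum_{\sigma}\ \prod_{e}w_e(\sigma(e))\prod_{e,f\text{ cross}}w_{e,f}(\sigma(e),\sigma(f)),
\]
where $\sigma$ ranges over the $H$-colorings of the diagram. Over the integers, $Z$ counts colorings, possibly subject to lists. Over the $(\min,+)$ semiring it is the minimum cost of a coloring.

The algorithm of Section~\ref{sse:decision} may assemble the same coloring in many ways. To count each coloring once, we allow only the split at the pivot. This requires slightly larger tables, since the pivot also depends on the colors of enclosed chords.

\begin{definition}\label{def:profile}
The \emph{profile} of an $H$-coloring of a window is the set of triples $(X,Y,c)$ such that $X$ is an inner block, $Y\ne X$ is any block, and some chord of $D(X,Y)$ has color $c$.
\end{definition}

The profile shows whether the window is uniform. If it is, we call the profile \emph{uniform}. A uniform profile determines the color of every leaving chord.

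\begin{lemma}\label{lem:profiles}
The $H$-colorings of a window have at most $N^{8|V(H)|}$ different profiles.
\end{lemma}
\begin{proof}
Place the $t\le2h$ blocks in convex position, in their natural order. For a color $c$, join $X$ and $Y$ whenever $(X,Y,c)$ is in the profile. Chords of equal color do not cross, so the resulting graph has no crossings. It is therefore a subgraph of a triangulation of the convex $t$-gon. There are at most $4^t$ triangulations, each with at most $2t$ edges. This leaves at most $16^t\le N^8$ graphs for each color, and these graphs determine the profile. \qed
\end{proof}

A \emph{join} for $(p,q)$ consists of an interior point $r$, uniform profiles $\Phi_1$ and $\Phi_2$ of $H$-colorings of $(p,r)$ and $(r,q)$, and a color for the chord that ends at $r$, if there is one. We require that the colors thus assigned to the junction agree on common chords and form an $H$-coloring $\tau$ of the junction. An $H$-coloring of $(p,q)$ \emph{realizes} the join if it extends $\tau$ and its restrictions to $(p,r)$ and $(r,q)$ have profiles $\Phi_1$ and $\Phi_2$. By Lemma~\ref{lem:glue}, these colorings correspond bijectively to the pairs consisting of an $H$-coloring of $(p,r)$ with profile $\Phi_1$ and an $H$-coloring of $(r,q)$ with profile $\Phi_2$.

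\begin{lemma}\label{lem:local}
All colorings that realize a given join have the same profile at $(p,q)$. Moreover, $r$ is the pivot either for all of them or for none. The profile, and which of the two cases holds, can be computed from the join in polynomial time.
\end{lemma}
\begin{proof}
The \emph{cells} of the join are the inner blocks of $(p,r)$, the inner blocks of $(r,q)$, the set $\{r\}$, and the outer blocks of $(p,q)$. They partition the points, and every block of $(p,q)$ is a union of cells.

Let $X$ and $Y$ be distinct cells with $X$ in the interior of $(p,q)$. We claim that the join determines the set of colors that occur in $D(X,Y)$. If both cells are inner blocks of $(p,r)$, this set is recorded in $\Phi_1$. If both are inner blocks of $(r,q)$, it is recorded in $\Phi_2$. In every other case $D(X,Y)$ is contained in the junction, and its colors are given by $\tau$. The claim extends to disjoint unions of cells $X$ and $Y$ with $X$ in the interior. In particular, the join determines the profile at $(p,q)$.

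Each interval $Q_i$ is a union of blocks of $(p,q)$. Hence the join determines which indices are safe, and so the block selected in Step~1 of Definition~\ref{def:pivot}. If this block does not contain $r$, then $r$ is not the pivot. Otherwise we follow Step~2. As long as the current interval $T$ contains $r$, both $T_1$ and $R(T)$ are unions of cells, so the join determines the next decision. The point $r$ is the pivot exactly when no decision discards the half that contains it. \qed
\end{proof}

Call a join \emph{canonical} if $r$ is the pivot and the resulting profile at $(p,q)$ is uniform.

\begin{theorem}\label{thm:count}
For every fixed square-free graph $H$, the partition function of a chord diagram with $m$ chords can be computed with $m^{O(|V(H)|)}$ semiring operations and elementary steps.
\end{theorem}
\begin{proof}
Define the weight of an $H$-coloring of a window as the product of the weights of all enclosed chords and of all crossing pairs that contain an enclosed chord. This is well defined, because a chord that crosses an enclosed chord meets the window. For a uniform profile $\Phi$, let $Z(p,q,\Phi)$ be the sum of the weights of the $H$-colorings of $(p,q)$ with profile $\Phi$. For $q=p+1$, only the empty profile occurs, with value $1$.

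Let $q>p+1$, and let $\sigma$ be an $H$-coloring of $(p,q)$ with a uniform profile. By Lemma~\ref{lem:pivot}, $\sigma$ realizes a join whose split point is its pivot. This join is canonical and is determined by $\sigma$. Hence $\sigma$ realizes exactly one canonical join.

For a join $\gamma$ with junction $J$, let $M=J\setminus\partial(p,q)$. These are the chords enclosed by $(p,q)$ but by neither $(p,r)$ nor $(r,q)$. Let $W(\gamma)$ be the product, under $\tau$, of the weights of the chords of $M$ and of the crossing pairs within $J$ that contain a chord of $M$. No chord enclosed by $(p,r)$ crosses one enclosed by $(r,q)$. Therefore the weight of a coloring that realizes $\gamma$ is $W(\gamma)$ times the weights of its restrictions to the two smaller windows. By Lemma~\ref{lem:local} and the bijection noted before it,
\[
Z(p,q,\Phi)=\sum_{\gamma}W(\gamma)\cdot Z(p,r,\Phi_1)\cdot Z(r,q,\Phi_2),
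\]
where $\gamma$ ranges over the canonical joins that yield the profile $\Phi$, and $r$, $\Phi_1$, and $\Phi_2$ are those of $\gamma$.

We evaluate this recurrence in order of increasing $q-p$, generating the uniform profiles of each window from its canonical joins. By Lemma~\ref{lem:profiles}, there are $N^{O(|V(H)|)}$ joins in total. Finally, every profile of $(0,N-1)$ is uniform, so $Z=\sum_\Phi Z(0,N-1,\Phi)$. \qed
\end{proof}

With integer weights, all intermediate values have polynomially many bits, both for counting and over the $(\min,+)$ semiring. An optimal coloring can be read off from the tables. Taking $H=K_3$ and using the diagram from the proof of Corollary~\ref{cor:book}, we obtain the following.

\begin{corollary}\label{cor:count}
For a graph with a fixed vertex order, the number of $3$-page book embeddings can be computed in polynomial time. Given an integer cost for placing each edge on each page, an embedding of minimum total cost can be found in polynomial time, if one exists.
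\end{corollary}

\subsection{Hardness Result for Targets with a 4-Cycle}\label{sse:hardness}

For the weighted problem, the hypothesis on $H$ cannot be weakened.

\begin{theorem}\label{thm:dichotomy}
Let $H$ be a fixed graph. If $H$ is square-free, then the partition function of a chord diagram with integer weights can be computed in polynomial time. Otherwise the problem is \sharpP-hard, even for weights in $\{0,1\}$.
\end{theorem}
\begin{proof}
The first statement follows from Theorem~\ref{thm:count}. For the second, let $a,b,a',b'$ be a $4$-cycle of $H$, in this order. We reduce from counting the independent sets of a bipartite graph $F$, which is \sharpP-complete~\cite{PB83}. Let $A$ and $B$ be the two sides of $F$.

Represent $A$ by nested chords and $B$ by nested chords, so that every chord of $A$ crosses every chord of $B$. Give a chord of $A$ weight $1$ on the colors $a$ and $a'$, give a chord of $B$ weight $1$ on the colors $b$ and $b'$, and set all other chord weights to $0$. For $u\in A$ and $v\in B$, let $w_{u,v}(a,b)=0$ if $uv$ is an edge of $F$, and set all other pair weights to $1$.

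Every assignment that uses $a$ or $a'$ on $A$ and $b$ or $b'$ on $B$ is an $H$-coloring. It has weight $1$ if the chords colored $a$ or $b$ form an independent set of $F$, and weight $0$ otherwise. All other $H$-colorings have weight $0$. Hence $Z$ is the number of independent sets of $F$. \qed
\end{proof}

\section{Open Problems}

We close with three questions. (i)~Can $3$-page book embeddings with a fixed order be computed in time of practical interest, say $O(n^3)$? (ii)~By Corollary~\ref{cor:book}, one can decide in $n^{t+O(1)}$ time whether deleting $t$ edges leaves a graph with such an embedding. Is this problem fixed-parameter tractable in $t$? (iii)~For which graphs $H$ that contain a $4$-cycle is $H$-coloring of circle graphs, with or without lists, solvable in polynomial time?

\end{document}
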